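\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}

\title{Denser $K_4$-Codes and the Erd\H{o}s--Gy\'arf\'as Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A central problem on graph codes, raised by Alon, asks how large a family of graphs on $[n]$ can be if no two of its members have a copy of $K_4$ as their symmetric difference. The best known constructions contain a $2^{-O(\sqrt{\log n})}$-fraction of all graphs, and go back to an edge-coloring found by Mubayi in 1998. We break this square-root barrier by constructing such a family, which is moreover a linear space, of density at least $2^{-(\log n)^{1/3+o(1)}}$. It comes from a coloring of $K_n$ with at most $2^{(\log n)^{1/3+o(1)}}$ colors in which every $K_4$ has a color that appears exactly once. The same coloring shows that the Erd\H{o}s--Gy\'arf\'as function satisfies $f(n,p,p-1)\le 2^{(\log n)^{1/3+o(1)}}$ for $4\le p\le 8$. In particular, it improves Mubayi's bound $f(n,4,3)\le 2^{O(\sqrt{\log n})}$.
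\end{abstract}

\section{Introduction}

How many graphs on a common vertex set can one choose if every two of them have to be related in a prescribed way? The best-known result of this kind is the theorem of Ellis, Filmus and Friedgut \cite{EFF} on triangle-intersecting families. Alon, Gujgiczer, K\"orner, Milojevi\'c and Simonyi \cite{AGKMS} placed the condition on symmetric differences instead of intersections, which leads to an analogue of coding theory for graphs. One of their questions was answered by Gishboliner, Jin and Sudakov \cite{GJS}, who found the largest families in which $G_1\setminus G_2$ and $G_2\setminus G_1$ are always isomorphic.

Much less is known when a single small symmetric difference is forbidden. Following Alon \cite{Alon}, a family $\mc G$ of graphs on $[n]$ is an \emph{$H$-code} if there are no $G_1,G_2\in\mc G$ whose symmetric difference is the edge set of a copy of $H$. The code is \emph{linear} if it is a subspace of $\F_2^{E(K_n)}$, and its \emph{density} is $|\mc G|/2^{\binom n2}$. Let $d_H(n)$ be the largest density of an $H$-code. Alon asked whether $d_H(n)\to0$ whenever $H$ has a positive even number of edges. He proved this, with a polynomial rate, for several classes of graphs, and singled out $H=K_4$ as an open case. For linear codes the answer is positive, and Versteegen \cite{Versteegen} showed that their density is $O(1/\log n)$.

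For $K_4$ a polynomial rate is impossible. As Hunter and Mubayi observed (see \cite{Alon}), a coloring of Cameron and Heath \cite{CH}, built on those in \cite{Mubayi,CFLS}, gives
\begin{equation}\label{eq:old}
d_{K_4}(n)\ge 2^{-O(\sqrt{\log n})}.
\end{equation}
Later work extended \eqref{eq:old} to $K_5$ \cite{BHZ,GXZ} and gave subpolynomial bounds for larger cliques \cite{Yip,LYY,OddCliques}. To our knowledge, \eqref{eq:old} itself has not been improved. It has the same shape as Behrend's bound for sets without three-term progressions, and one could suspect that it is close to the truth. Our main result shows that it is not, even for linear codes. Throughout, logarithms are to base 2 and
\[
\ell(n):=(\log n)^{1/3}(\log\log n)^{2/3}.
\]

\begin{theorem}\label{thm:code}
For every $n\ge4$ there is a linear $K_4$-code on $[n]$ of density at least $2^{-O(\ell(n))}$.
\end{theorem}

As in \cite{Alon}, the code is obtained from an edge-coloring of $K_n$ in which every $K_4$ has a color appearing an odd number of times. The least number of colors in such a coloring is the \emph{odd Ramsey number} of $K_4$. Our coloring has a stronger property, which was previously achieved with $2^{O(\sqrt{\log n})}$ colors (see \cite{Yip}).

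\begin{theorem}\label{thm:unique}
For every $n\ge4$ there is an edge-coloring of $K_n$ with $2^{O(\ell(n))}$ colors such that in every copy of $K_4$, some color appears on exactly one edge.
\end{theorem}

The exponent $1/2$ in \eqref{eq:old} is inherited from an older problem in Ramsey theory. Let $f(n,p,q)$ be the least number of colors in an edge-coloring of $K_n$ in which every $K_p$ receives at least $q$ colors. This function was introduced by Erd\H{o}s and Shelah and studied systematically by Erd\H{o}s and Gy\'arf\'as \cite{EG}. They proved that $f(n,p,p)\ge n^{1/(p-2)}-1$ and asked whether $f(n,p,p-1)$ is also polynomial in $n$. The first case, $p=4$, was settled in 1998 by Mubayi \cite{Mubayi}, who showed that
\[
f(n,4,3)\le 2^{O(\sqrt{\log n})}.
\]
Eichhorn and Mubayi \cite{EM} obtained the same bound for $f(n,5,4)$. Conlon, Fox, Lee and Sudakov \cite{CFLS} then proved that $f(n,p,p-1)\le 2^{(\log n)^{1-1/(p-2)+o(1)}}$ for all $p\ge4$. Mubayi's construction is also an ingredient of his bound $f(n,4,4)\le\sqrt n\cdot2^{O(\sqrt{\log n})}$ \cite{Mubayi44}. In the other direction, Fox and Sudakov \cite{FS} showed that $f(n,4,3)=\Omega(\log n)$. As far as we know, an exponent below $1/2$ has not been reached for any $p\ge4$.

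\begin{theorem}\label{thm:EG}
For $4\le p\le8$ we have $f(n,p,p-1)\le 2^{O(\ell(n))}$. Moreover, $f(n,4,4)\le\sqrt n\cdot2^{O(\ell(n))}$.
\end{theorem}

All three theorems follow from one statement, Theorem~\ref{thm:good}, which controls the four edges joining two disjoint edges of the same color.

\paragraph{Paper organization:}
In Section~\ref{sec:basics} we state Theorem~\ref{thm:good} and describe a simplified coloring, which already gives the bound on $f(n,4,3)$. Section~\ref{sec:proof} completes the construction and deduces Theorems~\ref{thm:code}--\ref{thm:EG}. Section~\ref{sec:concluding} discusses what remains open.

\section{Definitions, Common Prefixes, and a First Coloring}\label{sec:basics}

Our vertices will be binary strings of a fixed length, ordered lexicographically. For distinct strings $a,b$, let $\delta(a,b)$ be the first position in which they differ.

\begin{definition}[Good colorings]\label{def:good}
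A coloring $\varphi$ of the pairs of a set of binary strings is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] If $\varphi(ab)=\varphi(cd)$, then $\delta(a,b)=\delta(c,d)$.
\item[(G2)] If $a<b<c<d$ and $\varphi(ab)=\varphi(cd)$, then each of the colors $\varphi(ad)$ and $\varphi(bc)$ appears exactly once on the four edges $ac,ad,bc,bd$.
\end{itemize}
\end{definition}

For an integer $k\ge10$, put
\[
m:=\left\lfloor\frac{k}{\log(2k+1)}\right\rfloor,
\qquad\text{so that}\qquad 2\le m\le k\quad\text{and}\quad(2k+1)^m\le2^k.
\]

\begin{theorem}\label{thm:good}
For every $k\ge10$, the pairs of $\{0,1\}^{km^2}$ have a good coloring with at most $2^{11k}$ colors.
\end{theorem}

Property (G1) will be used as follows. Given a set $S$ of at least two strings, let $i$ be the first position in which they do not all agree. The \emph{split} of $S$ is the partition $S=L\cup R$ into the strings with a $0$ and the strings with a $1$ in position $i$. Every string of $L$ precedes every string of $R$. The edges between $L$ and $R$, which we call \emph{crossing}, have $\delta=i$, and all other edges in $S$ have $\delta>i$. Hence, under (G1), no color of a crossing edge appears inside $L$ or inside $R$.

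\subsection{Words, blocks and profiles}

A \emph{word} is an element of $\{0,1\}^k$, and a \emph{block} is a sequence $x=(x_1,\dots,x_m)$ of $m$ words. We view a vertex $a\in\{0,1\}^{km^2}$ as a sequence $(a^1,\dots,a^m)$ of $m$ blocks.

For words $s,t$, let $\lambda(s,t)\in\{0,\dots,k\}$ be the length of their longest common prefix, and define their \emph{signed first difference} by
\[
\eta(s,t):=\begin{cases}
0&\text{if }s=t,\\
\delta(s,t)&\text{if }s<t,\\
-\delta(s,t)&\text{if }s>t.
\end{cases}
\]
Note that $\eta(s,t)$ determines $\lambda(s,t)$.

\begin{definition}[Profiles]
A \emph{profile} is an element of $\mc P:=\{-k,\dots,k\}^m$. For blocks $x,y$, let
\[
\eta(x,y):=\big(\eta(x_1,y_1),\dots,\eta(x_m,y_m)\big)\in\mc P,
\qquad
\Lambda(x,y):=\sum_{j=1}^m\lambda(x_j,y_j).
\]
For $v,e\in\mc P$, let $v^e\in\mc P$ be obtained from $v$ by negating every coordinate $v_j$ that satisfies $v_j=e_j$. For a block $x$ and $e\in\mc P$, let $x|_e$ be the sequence whose $j$th entry consists of the first $|e_j|-1$ bits of $x_j$ if $e_j\ne0$, and is the whole word $x_j$ if $e_j=0$.
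\end{definition}

We have $|\mc P|\le2^k$ by the choice of $m$. Also, if $\eta(x,y)=e$ then $x|_e=y|_e$. The idea of recording the first difference in each of several subwords is due to Conlon, Fox, Lee and Sudakov \cite{CFLS}, and signs were added to their coloring by Cameron and Heath \cite{CH}. The next lemma shows that when two pairs of blocks have the same profile, the four profiles between the pairs are closely tied to one another.

\begin{lemma}\label{lem:blocks}
Let $x,y,x',y'$ be blocks with $\eta(x,y)=\eta(x',y')=e$, and suppose that $x_j=x'_j$ for some $j$ with $e_j\ne0$. Put $v=\eta(x,y')$. Then the following hold.
\begin{itemize}
\item[(i)] $\Lambda(x,y')=\Lambda(y,x')<\min\{\Lambda(x,x'),\Lambda(y,y')\}$.
\item[(ii)] $\eta(y,x')=v^e$, and $v^e\ne v$.
\item[(iii)] If $x|_e=y'|_e$, then $v=e$.
\end{itemize}
\end{lemma}

\begin{proof}
Call $i\in[m]$ \emph{active} if $e_i\ne0$ and $x_i,x'_i$ have the same first $|e_i|-1$ bits. By assumption, $j$ is active.

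Suppose that $i$ is not active. We claim that
\begin{equation}\label{eq:inactive}
\eta(x_i,x'_i)=\eta(x_i,y'_i)=\eta(y_i,x'_i)=\eta(y_i,y'_i)=v_i=(v^e)_i.
\end{equation}
If $e_i=0$, then $x_i=y_i$ and $x'_i=y'_i$, so the four values of $\eta$ coincide. Moreover, $v_i$ is negated in $v^e$ only if $v_i=0$. If $e_i\ne0$, then $x_i,y_i$ share a prefix of length $|e_i|-1$, so do $x'_i,y'_i$, and these two prefixes are different. All four values of $\eta$ equal the signed first difference of the two prefixes. In particular $|v_i|<|e_i|$, so $(v^e)_i=v_i$. This proves \eqref{eq:inactive}.

Now suppose that $i$ is active. Then the four words share their first $|e_i|-1$ bits. As the two pairs have the same sign, $x_i,x'_i$ have one value in position $|e_i|$ and $y_i,y'_i$ have the other. Therefore
\begin{equation}\label{eq:active}
\eta(x_i,y'_i)=e_i,\qquad\eta(y_i,x'_i)=-e_i,\qquad
\lambda(x_i,x'_i)\ge|e_i|,\qquad\lambda(y_i,y'_i)\ge|e_i|.
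\end{equation}

By \eqref{eq:inactive}, an inactive coordinate contributes equally to the four sums in (i). By \eqref{eq:active}, an active coordinate $i$ contributes $|e_i|-1$ to each of $\Lambda(x,y')$ and $\Lambda(y,x')$, and more to each of the other two sums. Since $j$ is active, (i) follows. The same two equations give $\eta(y,x')=v^e$, and $(v^e)_j=-v_j\ne0$, which proves (ii). Finally, suppose that $x|_e=y'|_e$. Since $y'|_e=x'|_e$, every $i$ with $e_i\ne0$ is active, and so $v_i=e_i$. For every $i$ with $e_i=0$ we have $x_i=y'_i$, and so $v_i=0$. This proves (iii).
\end{proof}

\subsection{Three colors on every $K_4$}\label{subsec:first}

Let $a<b$ be vertices, and suppose that position $\delta(a,b)$ lies in the $j$th word of the $u$th block. Define
\[
\psi(ab):=\Big(\delta(a,b),\ \ a^u_j,\ \ \eta(a^u,b^u),\ \ \Lambda(a^1,b^1),\dots,\Lambda(a^m,b^m)\Big).
\]
Thus $\psi$ records one word in full, the profile of one block, and a single number for each block.

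\begin{proposition}\label{prop:psi}
If $a<b<c<d$ and $\psi(ab)=\psi(cd)$, then neither $\psi(ad)$ nor $\psi(bc)$ belongs to $\{\psi(ac),\psi(bd)\}$.
\end{proposition}

\begin{proof}
Since $\delta(a,b)=\delta(c,d)$, the indices $u,j$ are the same for the two edges. We have $\eta(a^u,b^u)=\eta(c^u,d^u)$, the $j$th coordinate of this profile is nonzero, and $a^u_j=c^u_j$. So Lemma~\ref{lem:blocks} applies to $(x,y,x',y')=(a^u,b^u,c^u,d^u)$, and its first item gives
\[
\Lambda(a^u,d^u)=\Lambda(b^u,c^u)<\min\{\Lambda(a^u,c^u),\Lambda(b^u,d^u)\}.
\]
These four numbers are recorded in the same entry of the respective colors.
\end{proof}

This is enough for the first case of Theorem~\ref{thm:EG}. The coloring $\psi$ satisfies (G1), so every triangle receives at least two colors. Consider the split of a set of four vertices. If at least two colors appear inside the parts, then a crossing edge supplies a third. Otherwise the parts are two edges of the same color, and Proposition~\ref{prop:psi} gives two colors on the crossing edges. Now, $\psi$ uses at most $km^2\cdot2^{2k}(km+1)^m=2^{O(k)}$ colors on $2^{km^2}=2^{\Omega(k^3/\log^2k)}$ vertices. Hence $f(n,4,3)\le2^{O(\ell(n))}$.

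\section{Proofs of the Main Theorems}\label{sec:proof}

\subsection{Proof overview}

Proposition~\ref{prop:psi} does not separate $ad$ from $bc$. It therefore allows a $K_4$ made of three monochromatic perfect matchings, in which every color appears twice. To obtain a code we have to destroy these copies.

By Lemma~\ref{lem:blocks}(ii), the edges $ad$ and $bc$ have different profiles in block $u$. However, $u$ is not determined by $a$ and $d$, so whatever we record about this block must be recorded for all $m$ blocks. We can afford only $O(\log k)$ bits per block, while a profile takes about $k$ bits.

The point is that the profile of $bc$ can be computed from the profile $v$ of $ad$ and the profile $e$ of $ab$: it is $v^e$. We add to the color of $ab$ a hash of $a^u|_e$. If $ab$ and $cd$ have the same color, then $a^u|_e$ and $d^u|_e$ have the same hash. For given $a^u$ and $d^u$, this leaves at most $2m$ candidates for $e$, and hence for the profile of $bc$ (Lemma~\ref{lem:lists}). To tell $v$ apart from $2m$ known alternatives, $O(\log k)$ bits suffice (Lemma~\ref{lem:sketch}).

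\subsection{Short lists and sketches}

For each $e\in\mc P$, we shall choose a function $h_e$ from $\{x|_e:x\text{ is a block}\}$ to $[2^{2k}]$. Say that $e$ is a \emph{collision} for two blocks $x,z$ if $x|_e\ne z|_e$ and $h_e(x|_e)=h_e(z|_e)$.

\begin{lemma}\label{lem:lists}
The functions $h_e$ can be chosen so that every two blocks have fewer than $2m$ collisions.
\end{lemma}

\begin{proof}
Choose all values of all the functions independently and uniformly at random. A block has no collisions with itself. For distinct blocks $x,z$, each $e$ is a collision with probability at most $2^{-2k}$, and these events are independent for different $e$. So the probability that $x,z$ have at least $2m$ collisions is at most
\[
\binom{|\mc P|}{2m}2^{-4km}\le2^{2km}\cdot2^{-4km}=2^{-2km}.
\]
There are fewer than $2^{2km}$ pairs of distinct blocks, and the union bound completes the proof.
\end{proof}

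Fix such functions. For an ordered pair of blocks $(x,z)$, define the \emph{list}
\[
\mc L(x,z):=\{e\in\mc P:e\text{ is a collision for }x,z\}\cup\{\eta(x,z)\}.
\]
Then $|\mc L(x,z)|\le2m$. The next lemma uses evaluations of polynomials in the same way as Linial's color reduction in distributed computing \cite{Linial}.

\begin{lemma}\label{lem:sketch}
There is a function $\sigma$ on ordered pairs of blocks, taking at most $16k^4$ values, with the following property. Let $x,z,\tilde x,\tilde z$ be blocks and put $v=\eta(x,z)$. If $\eta(\tilde x,\tilde z)=v^e\ne v$ for some $e\in\mc L(x,z)$, then $\sigma(x,z)\ne\sigma(\tilde x,\tilde z)$.
\end{lemma}

\begin{proof}
Fix a prime $q$ with $2k^2<q\le4k^2$. For $v\in\mc P$, let
\[
Q_v(T):=\sum_{j=1}^mv_jT^{j-1}\in\F_q[T].
\]
Since $q>2k$, distinct profiles give distinct polynomials, and two such polynomials agree in at most $m-1$ points.

Let $(x,z)$ be a pair of blocks with profile $v$. As $2m(m-1)<q$, we can choose $t=t(x,z)\in\F_q$ such that
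\[
Q_v(t)\ne Q_{v^e}(t)\qquad\text{for every }e\in\mc L(x,z)\text{ with }v^e\ne v.
\]
Set $\sigma(x,z):=(t,Q_v(t))$. This function takes at most $q^2\le16k^4$ values. Now let $\tilde x,\tilde z,e$ be as in the statement, and suppose that $\sigma(\tilde x,\tilde z)=\sigma(x,z)$. The first entries show that $t(\tilde x,\tilde z)=t$. The second entries then give $Q_{v^e}(t)=Q_v(t)$, contrary to the choice of $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:good}}

Let $a<b$ be vertices, let $u$ be the first index with $a^u\ne b^u$, and let $e=\eta(a^u,b^u)$. Define
\[
\varphi(ab):=\Big(\psi(ab),\ \ h_e(a^u|_e),\ \ \sigma(a^1,b^1),\dots,\sigma(a^m,b^m)\Big).
\]

We first count the colors. There are $km^2\le k^3\le2^k$ possibilities for $\delta(a,b)$, at most $2^k$ each for the recorded word and profile, and $2^{2k}$ for the hash. For each block, the number of possibilities for $\Lambda$ and $\sigma$ together is at most
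\[
(km+1)\cdot16k^4\le32k^6\le(2k+1)^6.
\]
So the number of colors is at most $2^{5k}(2k+1)^{6m}\le2^{11k}$.

Property (G1) holds because $\delta$ is recorded. For (G2), let $a<b<c<d$ satisfy $\varphi(ab)=\varphi(cd)$. In view of Proposition~\ref{prop:psi}, it only remains to show that $\varphi(ad)\ne\varphi(bc)$. The edges $ab$ and $cd$ have the same $u$ and $e$. As in the proof of that proposition, Lemma~\ref{lem:blocks} applies to $(x,y,x',y')=(a^u,b^u,c^u,d^u)$. Put $v=\eta(a^u,d^u)$.

We claim that $e\in\mc L(a^u,d^u)$. Indeed, the equality of colors gives $h_e(a^u|_e)=h_e(c^u|_e)$. Since $\eta(c^u,d^u)=e$, we have $c^u|_e=d^u|_e$, and so
\[
h_e(a^u|_e)=h_e(d^u|_e).
\]
If $a^u|_e\ne d^u|_e$, then $e$ is a collision for $a^u,d^u$. Otherwise $e=v$ by Lemma~\ref{lem:blocks}(iii). This proves the claim.

By Lemma~\ref{lem:blocks}(ii), we have $\eta(b^u,c^u)=v^e\ne v$. Lemma~\ref{lem:sketch} now gives $\sigma(a^u,d^u)\ne\sigma(b^u,c^u)$. As $a<d$ and $b<c$, these values are the corresponding entries of $\varphi(ad)$ and $\varphi(bc)$. Hence $\varphi(ad)\ne\varphi(bc)$, and $\varphi$ is good. \qed

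\subsection{Proofs of Theorems~\ref{thm:code} and~\ref{thm:unique}}

By adjusting the implicit constants, we may assume from now on that $n$ is large. Take $k=\lceil2\ell(n)\rceil$. Then $\log(2k+1)\le\log\log n$, so $m\ge k/(2\log\log n)$ and
\[
km^2\ge\frac{k^3}{4(\log\log n)^2}\ge\log n.
\]
We identify $[n]$ with a subset of $\{0,1\}^{km^2}$ and restrict the coloring of Theorem~\ref{thm:good} to it. This gives a good coloring $\varphi$ of $K_n$ with $r\le2^{11k}=2^{O(\ell(n))}$ colors, which we fix for the rest of the section.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $S=L\cup R$ be the split of a set of four vertices. Suppose first that one part has three vertices. The split of that part consists of a vertex and an edge. This edge has a larger value of $\delta$ than the other five edges of $S$, so its color is unique by (G1).

Otherwise $L=\{a,b\}$ and $R=\{c,d\}$ with $a<b<c<d$. If $\varphi(ab)\ne\varphi(cd)$, then $\varphi(ab)$ appears only once in $S$. If $\varphi(ab)=\varphi(cd)$, then $\varphi(ad)$ appears on no other crossing edge by (G2), and it appears on neither $ab$ nor $cd$ by (G1).
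\end{proof}

The passage from colorings to codes is the one used by Alon \cite{Alon}.

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Identify the colors of $\varphi$ with $[r]$ and let $M=\lfloor5\log r\rfloor+1$. Choose $z_1,\dots,z_r\in\F_2^M$ one at a time, so that each is different from all sums of at most five earlier vectors, including the empty sum. This is possible because there are at most $r^5<2^M$ such sums. Then no nonempty set of at most six of these vectors sums to zero. Let
\[
\mc G:=\Big\{G\subseteq E(K_n):\ \sum_{ab\in G}z_{\varphi(ab)}=0\Big\}.
\]
This is a subspace of density at least $2^{-M}=2^{-O(\ell(n))}$. For a copy of $K_4$, the sum above equals the sum of $z_i$ over the colors $i$ that appear in it an odd number of times. There are at most six such colors, and there is at least one by the previous proof. So no copy of $K_4$ belongs to $\mc G$. Since $\mc G$ is closed under symmetric difference, it is a $K_4$-code.
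\end{proof}

\subsection{Proof of Theorem~\ref{thm:EG}}

For a set of vertices $S$, let $C(S)$ be the set of colors of $\varphi$ that appear inside $S$. We record two immediate consequences of (G2) for a split $S=L\cup R$.
\begin{itemize}
\item[(a)] If $C(L)\cap C(R)\ne\emptyset$, then the crossing edges receive at least three colors.
\item[(b)] If an edge inside $L$ and an edge inside $R$ have the same color, then each endpoint of either edge is joined to the two endpoints of the other by different colors.
\end{itemize}

\begin{lemma}\label{lem:three}
Every set $S$ of four vertices has $|C(S)|\ge3$. If equality holds, then its vertices can be named $a,b,c,d$, not necessarily in increasing order, so that one of the following holds.
\begin{itemize}
\item[(I)] The edges $da,db,dc$ have one color, $ca,cb$ have a second color, and $ab$ has the third.
\item[(II)] The split of $S$ is $\{a,b\}\cup\{c,d\}$, the four crossing edges have one color, and $ab$ and $cd$ have the other two.
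\end{itemize}
\end{lemma}

\begin{proof}
If the split has a part of size three, then this part has at least two colors and the crossing edges have at least one more. Equality gives (I). Suppose that both parts are edges. If they have the same color, then $|C(S)|\ge4$ by (a). If not, then $|C(S)|\ge3$, and equality gives (II).
\end{proof}

\begin{lemma}\label{lem:eight}
Every set $S$ of $p\le8$ vertices has $|C(S)|\ge p-1$.
\end{lemma}

\begin{proof}
We use induction on $p$, the case $p\le1$ being trivial. Let $S=L\cup R$ be the split of $S$ and let $\xi\ge1$ be the number of colors on crossing edges. Then $|C(S)|=|C(L)\cup C(R)|+\xi$. If $C(L)$ and $C(R)$ are disjoint, this is at least $(|L|-1)+(|R|-1)+1=p-1$. Otherwise $\xi\ge3$ by (a), so $|C(S)|\ge\max\{|L|,|R|\}+2$. This is at least $p-1$ unless $|L|=|R|=4$. In that case we are done unless $\xi=3$ and $C(L)=C(R)$ has size three. We show that this cannot happen.

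Suppose that $L$ or $R$ is of type (I) in Lemma~\ref{lem:three}. Its vertex $a$ is incident to all three colors of that part. By (b), the four crossing edges at $a$ have distinct colors, contradicting $\xi=3$.

So both $L$ and $R$ are of type (II). Let $L=L_0\cup L_1$ and $R=R_0\cup R_1$ be their splits. The color between $L_0$ and $L_1$ is the unique color of $C(L)$ with the smallest value of $\delta$, and likewise for $R$. Hence these two colors are equal. Thus (G2) applies to all $a\in L_0$, $b\in L_1$, $c\in R_0$ and $d\in R_1$. Since $\xi=3$, it shows that $\varphi(ac)=\varphi(bd)$, and that $\varphi(ad)$ and $\varphi(bc)$ are the other two crossing colors.

Fixing $b,d$, we see that all edges between $L_0$ and $R_0$ have the same color. Then, fixing $b,c$, we see that all edges between $L_0$ and $R_1$ have the same color. But $C(L)=C(R)$ implies that the edge $L_0$ has the same color as one of the edges $R_0,R_1$. This contradicts (b).
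\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EG}]
The first assertion is Lemma~\ref{lem:eight}. For the second, we combine $\varphi$ with the algebraic coloring of Mubayi \cite{Mubayi44}. Let $q$ be a prime with $\sqrt n\le q=O(\sqrt n)$, and assign distinct points $(a_1,a_2)\in\F_q^2$ to the vertices $a$. Color $ab$ by
\[
\big(\varphi(ab),\ \ a_1b_1-a_2-b_2,\ \ \mathbf 1[a_1=b_1]\big).
\]
This uses at most $2qr=\sqrt n\cdot2^{O(\ell(n))}$ colors.

Suppose that some four vertices receive at most three colors. By Lemma~\ref{lem:three}, their edges are partitioned into color classes exactly as under $\varphi$, and this partition is of type (I) or (II). In both types, $ac,bc$ have the same color and $ad,bd$ have the same color. Therefore
\[
(a_1-b_1)c_1=a_2-b_2=(a_1-b_1)d_1.
\]
Since $a\ne b$, this forces $a_1\ne b_1$, and hence $c_1=d_1$. In type (I), the edges $da,db,dc$ have the same third entry, so $a_1=d_1=b_1$, a contradiction. In type (II), the edges $ac,ad$ have the same second entry, so $c_2=d_2$ and $c=d$, again a contradiction.
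\end{proof}

\section{Concluding remarks}\label{sec:concluding}

Our results do not decide Alon's question of whether $d_{K_4}(n)\to0$. They show that if the answer is positive, then the convergence is slower than $2^{-(\log n)^c}$ for every $c>1/3$.

We have no matching bounds for Theorems~\ref{thm:code}--\ref{thm:EG}. The exponent $1/3$ arises because a color spends $O(k)$ bits on each of three scales: the bits of one word, the words of one block, and the blocks of the whole string. Mubayi's coloring uses two scales. It would be very interesting to know whether a fourth scale can be added, or whether $f(n,4,3)=2^{(\log n)^{1/3+o(1)}}$.

Finally, our argument does not give denser $K_5$-codes. Property (G2) makes the colors of $ad$ and $bc$ unique among four edges, but it does not prevent these colors from reappearing on the two edges that join a fifth vertex to $c$ and $d$. Is $d_{K_5}(n)\ge2^{-(\log n)^c}$ for some $c<1/2$ and all large $n$? Similarly, we do not know whether the first bound in Theorem~\ref{thm:EG} holds for every fixed $p$.

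\end{document}
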